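\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\F{{\mathbb F}}\def\A{{\mathbb A}}
\def\T{{\mathbb T}}\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cS{{\mathcal S}}\def\cC{{\mathcal C}}\def\cL{{\mathcal L}}
\def\fa{{\mathfrak a}}\def\fb{{\mathfrak b}}\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}\def\fj{{\mathfrak j}}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\SL{{\rm SL}}\def\Gal{{\rm Gal}}
\def\Frob{{\rm Frob}}\def\ord{{\rm ord}}\def\tr{{\rm tr}\,}\def\Br{{\rm Br}}
\def\N{{\rm N}}\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

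\title{A positive proportion of elliptic curves over an imaginary quadratic field satisfy the Birch and Swinnerton-Dyer rank conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be an imaginary quadratic field other than $\Q(\sqrt{-1})$ and $\Q(\sqrt{-2})$. We show that a positive proportion of all elliptic curves over $K$, ordered by height, have algebraic and analytic rank zero.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field. The {\it height} of an elliptic curve $E:y^2=x^3+Ax+B$ over $K$ is
$$H(E):=\prod_v\max\{|A|_v^3,|B|_v^2\}.$$
By the product formula, it does not depend on the equation. Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be an imaginary quadratic field other than $\Q(\sqrt{-1})$ and $\Q(\sqrt{-2})$. A positive proportion of elliptic curves over $K$, ordered by height, satisfy the Birch and Swinnerton-Dyer rank conjecture.
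\end{theorem}

Writing $S_2(E)$ for the $2$-Selmer group, what we prove is that
\begin{equation}\label{precise}
\liminf_{X\to\infty}\frac{\#\{E/K:\ S_2(E)=0,\ L(E,1)\ne0,\ H(E)<X\}}{\#\{E/K:\ H(E)<X\}}>0.
\end{equation}
These curves have rank zero, and their Tate--Shafarevich groups have no $2$-torsion. We do not obtain a majority, nor the finiteness of the whole Tate--Shafarevich group.

The difficulty is to show that $L(E,1)\neq0$. Almost all curves over $K$ have no relation to classical modular forms, and the group $\GL_2$ over $K$ has no Shimura variety. We prove two converse theorems in this setting. Let $\Delta$ be the discriminant of any Weierstrass equation for $E$, and let $a_v(E)$ be the trace of Frobenius at $v$. Call $E$ {\it admissible} if:
\begin{itemize}
\item[(a)] $E$ is semistable, every prime above $2$ is bad, and $\ord_\fq(\Delta)$ is odd at every bad prime $\fq$;
\item[(b)] $\Gal(K(E[2])/K)\cong S_3$, and there is a prime $\ell_0\equiv1\pmod 4$, split in $K$, such that exactly one of the two primes above $\ell_0$ is bad;
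\item[(c)] $E$ is modular.
\end{itemize}

\begin{theorem}\label{crit0}
Let $K$ be any imaginary quadratic field. If $E/K$ is admissible and $S_2(E)=0$, then $L(E,1)\neq0$.
\end{theorem}

\begin{theorem}\label{crit1}
There is an integer $n=n(K)\geq2$ with the following property. Let $E/K$ be admissible. Let $\fa,\fb$ be primes of $K$ above distinct rational primes $\geq5$ that split in $K$ and lie below no bad prime. Let $\chi$ be a quadratic character ramified exactly at $\fa$ and $\fb$. Suppose that:
\begin{itemize}
\item[{\rm (a)}] $a_\fa(E)$ is odd;
\item[{\rm (b)}] $\N\fb\equiv-1\pmod{2^n}$, $a_\fb(E)=0$, and $\Delta$ is not a square in $K_\fb$;
\item[{\rm (c)}] $S_2(E)$ has order $2$ and injects into $H^1(K_\fb,E[2])$.
\end{itemize}
Then the twist $E^\chi$ satisfies $S_2(E^\chi)=0$ and $L(E^\chi,1)\neq0$.
\end{theorem}

Both criteria are needed, because we do not know how root numbers are distributed among admissible curves. Theorem~\ref{main} follows by combining them with the Selmer averages of Bhargava--Shankar--Wang \cite{BSW} and the modularity theorem of Caraiani--Newton \cite{CN}.

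The proofs of Theorems~\ref{crit0} and~\ref{crit1} use neither Euler systems nor Eisenstein congruences. The representation $E[2]$ is dihedral, induced from $M=K(\sqrt\Delta)$. The Fricke involution $w$ of the Bianchi manifold attached to $E$ fixes a family of closed geodesics belonging to this same field $M$. The modular symbol that computes $L(E,1)$ is stable under $w$, and exactly one of its fixed points lies on these geodesics. P.~A.~Smith's fixed point theory then shows that the period is odd, provided that the cohomology class of $E$ survives in localized equivariant cohomology.

To show that it survives, we prove that $w$ acts trivially modulo $2$ on all classes congruent to $E$. The Selmer hypothesis forces every relevant lift of $E[2]$ to be dihedral modulo $2$, and the reciprocity law then determines its sign. We handle torsion in cohomology by passing to a Taylor--Wiles cover. The local properties of Galois representations that we need are available only over larger CM fields, so we take this step over a quartic field and descend to $K$ by a second use of Smith theory.

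Over $\Q$, Bhargava, Skinner and Zhang \cite{BSZ} proved the rank conjecture for more than $66\%$ of curves by combining Selmer averages with converse theorems, and we follow that plan. The converse theorem recently announced by OpenAI \cite{OA} (see also \cite{BT}), combined with \cite{BS5}, raises this to $83.75\%$; we do not use it. Over imaginary quadratic fields, Loeffler and Zerbes \cite{LZ} have conditional results in the opposite direction, from $L(E,1)\ne0$ to the finiteness of $E(K)$. We know of no earlier positive proportion result for the rank conjecture over a field with a complex place.

Several ideas below come from elsewhere. Smith theory for Hecke operators, and the resulting base change modulo $2$, are due to Treumann--Venkatesh \cite{TV}. Our use of Taylor--Wiles covers is a finite-level form of the method of Calegari--Geraghty \cite{CG}, which Allen--Khare--Thorne \cite{AKT} applied at $p=2$ over CM fields. Over $\Q$, Atkin--Lehner signs and dihedral representations modulo $2$ appear together in Calegari--Emerton \cite{CE}, and Dummigan \cite{Du} related $S_2(E)$ to deformations of $E[2]$. Lowering Selmer ranks by twisting follows Mazur--Rubin \cite{MR}.

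\section{Preliminaries}

Throughout, $\eps$ is the $2$-adic cyclotomic character and $\Frob$ is arithmetic Frobenius. We let $\cO$ be the ring of integers of a large finite extension of $\Q_2$, containing a primitive cube root of unity $\omega$, and we let $k$ be its residue field.

\subsection{Selmer averages and modularity}

A {\it large family} of elliptic curves over $K$ is one defined by local conditions, each closed, of positive measure, and with boundary of measure zero, which for almost all $v$ allow every curve whose minimal discriminant has valuation at most $1$.

\begin{theorem}[\cite{BSW}]\label{avg}
The number of elliptic curves over $K$ of height less than $X$ is asymptotic to a positive multiple of $X^{5/6}$, and every large family has positive density. In a large family, the average number of nonzero elements of $S_2(E)$ is at most $2$.

Suppose that $\#E(K_v)/2E(K_v)=2$ throughout the family at each of $m$ given odd primes $v$. Then the average number of nonzero elements of $S_2(E)$ that are locally trivial at all of these primes is at most $2^{1-m}$.
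\end{theorem}

The last assertion comes from the same count, as in \cite{BSk} over $\Q$. In \cite{BSW}, Selmer elements are counted as orbits of binary quartic forms with weights defined by congruence conditions. The result is a product of local masses, the mass at $v$ being the integral over $E$ of $\#(E(K_v)/2E(K_v))/\#E(K_v)[2]$. Local triviality at $v$ is the congruence condition that the quartic have a root in $K_v$, and imposing it replaces the numerator by $1$.

We call $E$ {\it modular} if there is a cuspidal representation $\pi$ of $\PGL_2(\A_K)$, cohomological for trivial coefficients, with Hecke eigenvalues $a_v(E)$ for almost all $v$. By \cite{Va}, $\pi_v$ is then unramified at good primes, and is an unramified twist of the Steinberg representation at multiplicative primes.

\begin{theorem}[{\cite[\S\S6--7]{CN}}]\label{modular}
An elliptic curve over $K$ whose mod $5$ representation is surjective is modular. Hence, by Hilbert irreducibility, $100\%$ of elliptic curves over $K$ are modular.
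\end{theorem}

\subsection{Local Selmer conditions}

For a finite place $v$ of a number field $L$, let $\cL_v(E)\subset H^1(L_v,E[2])$ be the image of the Kummer map.

\begin{lemma}\label{local}
{\rm (i)} Let $v\nmid2$ be a good prime. Then $\cL_v(E)$ is the group of unramified classes, and it meets $\cL_v(E')$ trivially if $E'$ is a ramified quadratic twist of $E$. If $a_v(E)$ is odd, then $H^1(L_v,E[2])=0$.

{\rm (ii)} Let $v$ be a multiplicative prime with $\ord_v(\Delta)$ odd. Then $\cL_v(E)$ is the image of $H^1(L_v,\mu_2)$, where $\mu_2\subset E[2]$ is the unique stable line. If $v\nmid2$, this is the group of unramified classes.
\end{lemma}

\begin{proof}
The first part of (i) is \cite[Lemmas 2.10 and 2.11]{MR}. If $a_v(E)$ is odd, Frobenius has order $3$ on $E[2]$, so $H^0$, $H^2$ and hence $H^1$ vanish.

In (ii), the kernel of $H^1(L_v,\mu_2)\to H^1(L_v,E[2])$ is generated by $\Delta$. So the image is generated by classes of units. These lie in $\cL_v(E)$, because the torus uniformizing $E$ has trivial $H^1$ over the ring of integers. The image and $\cL_v(E)$ both have order $2|2|_v^{-1}$, so they are equal. If $v\nmid 2$, they are unramified, and the unramified classes form a group of order $2$.
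\end{proof}

\subsection{Arithmetic manifolds}

Fix an admissible $E$. Let $L\supset K$ be a multiquadratic field over which $E[2]$ still has image $S_3$, and put $d=[L:\Q]/2$. Let $G=\PGL_2$ and let $\mathcal H$ be hyperbolic $3$-space. For a compact open subgroup $\cU=\prod\cU_v$, set
$$X_\cU=G(L)\backslash\big(\mathcal H^d\times G(\A_{L,f})/\cU\big).$$
We always assume that $\cU_v$ lies in a pro-$\ell$ Iwahori subgroup at some place with $L_v=\Q_\ell$ and $\ell\ge5$. Then $G(L)$ acts freely, and $X_\cU$ is an oriented manifold of dimension $3d$. We write $\fm$ for the Hecke ideal generated by $2$ and the $T_v-a_v(E)$, where $v$ runs over the primes of degree one outside a finite set.

Suppose $\cU_v$ is an Iwahori subgroup. Let $w_v$ be the Atkin--Lehner involution, let $p$ be the projection to hyperspecial level at $v$, and put $e=p^*p_*$. Then, already on singular cochains,
\begin{equation}\label{iw}
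p_*p^*=\N v+1,\qquad p_*w_vp^*=T_v,\qquad U_v=(e-1)w_v.
\end{equation}
For $v\nmid2$ it follows that
\begin{equation}\label{z}
z_v:=U_v+\N v\cdot U_v^{-1}=ew_v+w_ve-(\N v+1)w_v.
\end{equation}

\begin{lemma}\label{vanish}
Let $\cV$ be the local system attached to a finite $\Z_2[\cU]$-module.
\begin{itemize}
\item[{\rm (i)}] $H^0(X_\cU,\cV)_\fm=0$ and $H^*_c(X_\cU,\cV)_\fm=H^*(X_\cU,\cV)_\fm$. Pullback to a smaller level is injective on $H^1(X_\cU,\cV)_\fm$.
\item[{\rm (ii)}] If $d\le2$, then $H^i(X_\cU,\cV)_\fm=0$ unless $d\le i\le 2d$.
\item[{\rm (iii)}] {\rm (Ihara's lemma)} If $d=1$ and $\cU_v$ is hyperspecial, then $(\alpha,\alpha')\mapsto p^*\alpha+w_vp^*\alpha'$ is injective on $H^1(X_\cU,k)_\fm^{\oplus2}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\SL_2(L_{v'})$ fixes a mod $2$ class, then $T_{v'}$ acts on it as a sum of $\N v'+1$ equal terms, and so kills it. On the other hand, $T_{v'}\notin\fm$ for infinitely many $v'$. By strong approximation this disposes of $H^0$, and injectivity on $H^1$ follows by inflation--restriction. The boundary cohomology vanishes at $\fm$ because $E[2]$ is absolutely irreducible \cite[\S4]{NT}.

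For (ii), duality and the Hochschild--Serre spectral sequence reduce us to showing that $H^1(X_\cU,\F_2)_\fm=0$ for all $\cU$ when $d=2$. Take the direct limit of $H^1$ over all levels. Its stalk at a connected component of the tower is $\varinjlim H^1(\Gamma,\F_2)$, taken over congruence subgroups $\Gamma$. By Chevalley's theorem on units, these cofinally come from $\SL_2$. Serre's theorem \cite{Se} says that the congruence kernel of $\SL_2$ over a ring of $S$-integers with infinitely many units is finite, so the stalks are finite. Since $\SL_2(L_{v'})$ has no proper subgroup of finite index, it acts trivially on the limit. A class that dies in the limit comes from some $H^1(\cU/\cU',H^0(X_{\cU'}))$. Thus $T_{v'}^2$ kills $H^1(X_\cU,\F_2)$ for almost all $v'$.

For (iii), the Mayer--Vietoris sequence shows that the kernel comes from $H^1$ of the double mapping cylinder of $p$ and $pw_v$. The fundamental groups of this space are $\{v,\infty\}$-arithmetic congruence groups, so the same argument applies.
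\end{proof}

\subsection{Galois representations attached to torsion classes}

Call a rational prime {\it special} for $L$ if it splits in an imaginary quadratic subfield of $L$. In this subsection we assume the following.
\begin{itemize}
\item $4\le[L:\Q]\le16$, and $2$ is special.
\item Above $2$, each $\cU_v$ is hyperspecial or Iwahori.
\item Above an odd prime $\ell$, each $\cU_v$ is hyperspecial, or else $\ell$ is special and $\cU_v$ lies between an Iwahori subgroup and its pro-$\ell$ radical.
\end{itemize}
By condition (b) of admissibility, the Galois closure of $K(E[2])$ over $\Q$ has group $S_3\wr\Z/2\Z$. So there are rational primes, totally split in $L$, above which every Frobenius has order $3$ on $E[2]$. This means that $E[2]$ is decomposed generic in the sense of \cite{ACC}.

Let $\T$ be the $\cO$-algebra generated by the operators $T_v$, $U_v$ and the diamond operators acting on a finite sum $H=\bigoplus_mH^*(X_\cU,\cO/2^m)_\fm$. Call an ideal {\it negligible} if its elements satisfy $x^N=0$, where $N$ is an absolute constant.

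\begin{theorem}[\cite{ACC,CN}]\label{galois}
There are a negligible ideal $I\subset\T$ and a lift $\rho:G_L\to\GL_2(\T/I)$ of $E[2]$, with determinant $\eps$, having the following properties.
\begin{itemize}
\item[{\rm (i)}] Let $v\nmid 2$ lie above a prime that is special or unramified in $L$. If $\cU_v$ is hyperspecial, then $\rho$ is unramified at $v$ and $\tr\rho(\Frob_v)=T_v$.
\item[{\rm (ii)}] If $v\nmid2$ and $\cU_v$ is not hyperspecial, then $\tr\rho=t_v+\eps t_v^{-1}$ on the Weil group of $L_v$. Here $t_v$ is the character given by the diamond operators on inertia and by $U_v$ on a Frobenius element.
\item[{\rm (iii)}] Suppose that $\cU_v$ is Iwahori and $U_v$ is invertible on $H$ for all $v\mid2$. For such $v$, let $\eta$ be the unramified character with $\eta(\Frob_v)=U_v$. Then, for $g,h\in G_{L_v}$,
$$\tr\rho(g)=\eta(g)+\eps\eta^{-1}(g),\qquad \big(\rho(g)-\eps\eta^{-1}(g)\big)\big(\rho(h)-\eta(h)\big)=0.$$
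\item[{\rm (iv)}] Suppose that the maximal real subfield of $L$ has at least four places above $2$, and that $H$ contains a system of eigenvalues in which $U_v$ is a unit at every Iwahori place $v\mid2$. Then, at every hyperspecial place above $2$, $E[2]$ has a crystalline lift with Hodge--Tate weights $0$ and $1$.
\end{itemize}
\end{theorem}

These representations were constructed by Scholze \cite{Sch}. Parts (i)--(iii) are \cite[Thms.~2.3.7, 3.1.1 and 5.5.1]{ACC}. Part (iv) is contained in \cite[Thm.~4.2.15]{CN}, in the crystalline and the mixed crystalline--ordinary cases.

\begin{remark}\label{glue}{\em
The sources treat $\GL_2$. Its arithmetic manifold $\tilde X$ is a principal bundle over $X_\cU$ under a compact abelian group $\mathcal Z$ coming from the center. The spectral sequence $H^a(B\mathcal Z,H^b(\tilde X))\Rightarrow H^{a+b}(X_\cU)$ is Hecke equivariant and has boundedly many rows, so the statements pass to $\PGL_2$. We have also twisted by $\eps$.

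Since $E[2]$ is absolutely irreducible, a lift is determined by its trace, and (i)--(iii) can be written as identities between traces and Hecke operators. By Chebotarev's theorem, all traces lie in the subalgebra generated by the $T_v$ of degree one. So the separate statements hold for a single $\rho$. For the same reason, we may replace $H$ by a direct sum over boundedly many levels.
}\end{remark}

\subsection{Smith theory}\label{smith}

Let $s$ be an involution of a manifold $X$ of finite type, and let $\cV$ be an equivariant local system in characteristic $2$. The Borel cohomology $H_s^*(X,\cV)$ is a module over $H^*(\Z/2\Z,\F_2)=\F_2[u]$. Put $\hat H_s(X,\cV)=H^*_s(X,\cV)[u^{-1}]$. We use three standard facts (see \cite{TV}).
\begin{itemize}
\item There is a spectral sequence $H^a(\langle s\rangle,H^b(X,\cV))\Rightarrow H_s^{a+b}(X,\cV)$.
\item Restriction to the fixed locus is an isomorphism $\hat H_s(X,\cV)\cong\hat H_s(X^s,\cV)$.
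\item An equivariant correspondence, given by two finite coverings, acts on $\hat H_s(X^s,\cV)$ through its own fixed locus.
\end{itemize}

Let $L'/L$ be a quadratic extension with involution $\sigma$. Let $\cU'$ be a $\sigma$-stable level over $L'$, and let $\cU=\cU'\cap G(\A_{L,f})$. Let $t$ be a polynomial over $\F_2$ in operators $T_{v'}$ and $U_{v'}$ at places split over $L$. Write $\Br(t)$ for the result of replacing each $v'$ by the place below it.

\begin{lemma}[\cite{TV}]\label{brauer}
Restriction gives a surjection $\hat H_\sigma(X_{\cU'},\cV)\to\hat H_\sigma(X_\cU,\cV)$ that carries the action of $t\cdot\sigma(t)$ to that of $\Br(t)$. In particular, if $t$ kills $H^*(X_{\cU'},\F_2)_\fm$, then a power of $\Br(t)$, bounded in terms of $[L:\Q]$, kills $H^*(X_\cU,\F_2)_\fm$.
\end{lemma}

\begin{proof}
Because $G(L')$ acts freely, an element of $G(L')$ identifying two points of $X_\cU$ is fixed by $\sigma$. So $X_\cU$ injects into $X_{\cU'}^\sigma$, as a union of components. If $t=\sum m_i$ is a sum of monomials, then $t\cdot\sigma(t)$ is the disjoint union of the correspondences $m_i\sigma(m_j)$. Only those with $i=j$ have fixed points, and over $X_\cU$ these form the correspondence $\Br(m_i)$. For the last assertion, multiply $t$ by an element outside $\fm$ so that it kills all of the cohomology, and use the spectral sequence.
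\end{proof}

\section{Proofs of Theorems \ref{crit0} and \ref{crit1}}

\subsection{Setup and notation}\label{setup}

We prove the two theorems together. For Theorem~\ref{crit1}, put $B=\{\fb\}$. For Theorem~\ref{crit0}, put $B=\emptyset$ and $\chi=1$, ignore all mention of $\fb$, and choose any prime $\fa$ satisfying the conditions placed on $\fa$ in Theorem~\ref{crit1}. The integer $n$ will be specified in the proof of Proposition~\ref{overF}.

Let $\fn$ be the conductor of $E$. Take $\Delta$ to be a unit at $\fa$ and $\fb$, and set
$$M=K(\sqrt\Delta),\qquad \delta=\begin{pmatrix}0&1\\ \Delta&0\end{pmatrix}\in G(K).$$
The involution $\delta$ lies in a torus $T$ with $T(K)=M^\times/K^\times$, where it is the class of $\sqrt\Delta$.

At each finite place $v$, the element $\delta$ acts as a reflection on the apartment of the diagonal torus in the Bruhat--Tits tree. If $v\nmid\fn$ it fixes a vertex, and we let $\cU_v$ be the stabilizer of that vertex. If $v\mid\fn$ it reverses an edge, and we let $\cU_v$ be the Iwahori subgroup of that edge. The one exception is $\fa$, which splits in $M$. There we take the pro-$\ell$ Iwahori subgroup of an edge that starts at the fixed vertex and lies in the apartment of $T$.

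Put $X=X_\cU$. Let $w\in G(\A_{K,f})$ have component $\delta$ at the primes dividing $\fn\fa$ and $1$ elsewhere. Then $w\cU=\delta\cU$, and $w$ acts on $X$ as the involution
$$w=\langle-1\rangle_\fa\prod_{\fq\mid\fn}w_\fq.$$

The group $\cU_\fb$ acts on $\PP^1(\F_q)$, where $q=\N\fb$. For a ring $\Lambda$, let $\cS(\Lambda)$ be the module of $\Lambda$-valued functions on $\PP^1(\F_q)$ with sum zero. If $2^n\Lambda=0$, it contains the constants, and we put $\cC(\Lambda)=\cS(\Lambda)/\Lambda$. This module is free over $\Lambda$ and self-dual. If $B=\emptyset$, put $\cS(\Lambda)=\cC(\Lambda)=\Lambda$.

\subsection{A quartic field and a tower of covers}

\begin{lemma}\label{field}
There is a constant $c=c(K)$ with the following property. For every $s\geq3$ there is a good prime $r\equiv-1\pmod{2^s}$, inert in $K$ and with $a_r(E)$ odd, such that $F=K(\sqrt{-r})$ satisfies:
\begin{itemize}
\item every prime dividing $2\,{\rm disc}(K)\,\N(\fn\fa\fb)$ is special for $F$;
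\item the primes of $K$ dividing $2\fa\fb$ split in $F$;
\item $\ord_2(\N\fq+1)\le c$ for every odd bad prime $\fq$ of $F$.
\end{itemize}
\end{lemma}

\begin{proof}
We prescribe the symbol $(\frac{-r}\ell)$ for the odd primes $\ell$ dividing ${\rm disc}(K)\N(\fn\fa\fb)$. We take it to be $-1$ if $\ell\equiv3\pmod4$, $\ell$ splits in $K$, and $\ell\mid\N\fn$. We take it to be $+1$ for all other $\ell\ne\ell_0$. We choose it at $\ell_0$ so that $(\frac{\N\Delta}r)=1$. The three listed properties follow, since $\N\fq\equiv1\pmod4$ unless $\fq$ divides ${\rm disc}(K)$. By quadratic reciprocity, $r$ is inert in $K$.

The maximal abelian subfield of the Galois closure of $K(E[2])$ is $K(\sqrt{\N\Delta})$. So these congruences on $r$ say only that $\Frob_r\in S_3\wr\Z/2\Z$ interchanges the two factors and that its square is even in each. By Chebotarev's theorem, we may arrange for the square to have order $3$.
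\end{proof}

The integer $s$ will be chosen later, in terms of $n$ only.

\begin{lemma}\label{selF}
Let $x\in H^1(F,E[2])$ lie in $\cL_v(E)$ for every $v$ not above $B$. Then $x$ is unramified above $B$. If $x$ is locally trivial above $B$, then $x=0$.
\end{lemma}

\begin{proof}
Suppose the group of such classes that are trivial above $B$ is nonzero. It then has a nonzero element fixed by $\Gal(F/K)$. This element descends to $K$, since $E(F)[2]=0$. By Lemma~\ref{local} the descended class lies in $S_2(E)$: the condition is vacuous at $r$, and at the inert primes it says that the class is unramified. The class is also trivial at $B$, which contradicts the hypothesis on $S_2(E)$. This proves the second assertion.

Now let $B=\{\fb\}$. By the second assertion and Poitou--Tate duality, the classes $x$ form a group of order $4$. By Lemma~\ref{local}, $E$ and its twist by $-r$ have the same $2$-Selmer group over $K$. This group has order $2$, so by the Cassels--Tate pairing both curves have $2^\infty$-Selmer corank one. Hence $S_2(E/F)$ has order at least $4$, and it contains every $x$.
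\end{proof}

Choose units $u_1\in K(\sqrt\Delta)$ and $u_2\in K(\sqrt{-r\Delta})$ of infinite order and of norm $1$ to $K$. They are multiplicatively independent. By Kummer theory, their $2$-power roots generate an extension of $F(\sqrt\Delta,\mu_{2^\infty})$ whose group is open in $\Z_2^2$. Being pro-$2$ over $F(\sqrt\Delta)$, this extension is disjoint from the cubic extension $F(E[2])$.

Hence, for every $J$, Chebotarev's theorem gives a prime $\fp$ of $K$, of degree one and split in $F(\sqrt\Delta)$, with these properties: $a_\fp(E)$ is odd, $\N\fp\equiv1\pmod{2^{J+1}}$, and each $u_i$ generates a subgroup of bounded index in the quotient of $\F_\fp^\times$ of order $2^J$. From now on, ``bounded'' means independently of $J$.

For $0\le j\le J$, define a cover $X_j$ of $X$ as follows. At $\fp$, take the Iwahori subgroup of an edge that starts at the fixed vertex and lies in the apartment of $T$, and require the ratio of the diagonal entries to be a $2^j$-th power modulo $\fp$. This group contains $\delta$.

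The same recipe over $F$, applied at both primes above $\fa$ and at both primes above $\fp$, gives manifolds $Z_j$ with an involution $w$. The covering $Z_J\to Z_0$ has group $\Gamma=(\Z/2^J\Z)^2$. Since $\Gal(F/K)$ fixes $u_1$ and inverts $u_2$,
\begin{equation}\label{units}
u_1,u_2\in T(F)\ \mbox{ generate a subgroup of bounded index in }\Gamma.
\end{equation}
On $Z_j$ we use the local system $\cV=\cC(\Z/2^n)\otimes\cC(\Z/2^n)$, with one factor for each prime above $\fb$, and we write $\bar\cV=\cV/2\cV$.

\subsection{A reciprocity law for lifts of $E[2]$}

Let $\Sigma$ be the set of places of $F$ above $\fa$, $\fp$ and $r$. At each of them, Frobenius has order $3$ on $E[2]$.

\begin{proposition}\label{recip}
Let $A$ be a finite local $\cO$-algebra with maximal ideal $\fm_A$. Let $\rho:G_F\to\GL_2(A)$ be a lift of $E[2]$ with determinant $\eps$, unramified outside $\fn$, $\Sigma$ and $B$. Suppose that:
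\begin{itemize}
\item[{\rm (a)}] at each $\fq\mid\fn$ we have $\rho\cong\eta_\fq\otimes\left(\begin{smallmatrix}\eps&*\\0&1\end{smallmatrix}\right)$, with $\eta_\fq$ unramified and $\eta_\fq^2=1$;
\item[{\rm (b)}] at each place above $B$, the trace of $\rho$ is $2$ on inertia and $0$ on a Frobenius element.
\end{itemize}
Then there is a character $\theta:T(\A_F)/T(F)\to(1+\fm_A)/(1+2\fm_A)$, trivial on local units outside $\Sigma$ and $B$, such that:
\begin{itemize}
\item[{\rm (i)}] $\theta_\fq(\delta)=\eta_\fq(\Frob_\fq)a_\fq(E)$ for $\fq\mid\fn$, and $\theta_v(\delta)=1$ for all other $v\notin\Sigma$;
\item[{\rm (ii)}] if $v\in\Sigma$ and $\phi$ is a Frobenius element at $v$, then the eigenvalues $x,x'$ of $\rho(\phi)$ can be ordered so that
$$\tr\rho(\gamma\phi)\equiv\theta(\gamma)x+\theta(\gamma)^{-1}x'\pmod{2\fm_A}$$
for all $\gamma$ in inertia at $v$.
\end{itemize}
\end{proposition}

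\begin{proof}
Let $\rho_0$ be the representation on $T_2E\otimes A$, and let $G_0$ be the absolute Galois group of $F(\sqrt\Delta)$. Choose $\tau\in G_0$ that generates a pro-$3$ group and acts nontrivially on $E[2]$. Choose bases so that $\rho(\tau)=\rho_0(\tau)={\rm diag}(\omega,\omega^2)$ and $\rho\equiv\rho_0\pmod{\fm_A}$. Write
$$\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad\rho_0=\begin{pmatrix}a_0&b_0\\c_0&d_0\end{pmatrix}.$$
Modulo $\fm_A$ these are diagonal on $G_0$ and antidiagonal off $G_0$. Up to a diagonal conjugation, $\rho_0$ is defined over $\Z_2[\omega]$. So $b_0$ and $c_0$ take values in $2A$ on $G_0$.

Let $\fj$ be the ideal generated by $2$, $b(G_0)$ and $c(G_0)$. We claim that, on $G_0$,
\begin{equation}\label{claim}
b/d\equiv b_0/d_0,\qquad c/a\equiv c_0/a_0\pmod{\fm_A\fj}.
\end{equation}
By symmetry it suffices to treat $b$. Apply any linear functional on $\fj/\fm_A\fj$ to $b/d-b_0/d_0$. The result is a cocycle $\xi$ on $G_0$ for the cubic character $a/d\bmod\fm_A$. By Shapiro's lemma, it defines a class in $H^1(F,E[2])\otimes A/\fm_A$. We check the hypotheses of Lemma~\ref{selF}.

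There is no condition at $\Sigma$, and $\xi$ is unramified outside $\fn$, $\Sigma$ and $B$. At $\fq\mid\fn$, let $D$ be a decomposition group and let $D_0=D\cap G_0$, which acts trivially on $E[2]$. By Lemma~\ref{local}(ii), we must show that the homomorphism $\xi|_{D_0}$ extends to $D$. Choose local bases as in (a), for $\rho$ and for $\rho_0$, that agree modulo $\fm_A$. Then on $D$,
\begin{equation}\label{tate}
\rho=\eta_\fq\big(1+(\eps-1)P+\kappa Q\big),
\end{equation}
where $P$ and $Q$ are the matrix units $E_{11}$ and $E_{12}$ of the local basis, and $\kappa$ is a cocycle for $\eps$. The same holds for $\rho_0$, with data congruent to these modulo $\fm_A$. Since $D\not\subset G_0$, the entry $Q_{12}$ in the global basis is a unit. So on $D_0$ we have $\kappa\in\fj$ and
$$b/d-b_0/d_0\equiv(\kappa-\kappa_0)Q_{12}\pmod{\fm_A\fj}.$$
Now $\kappa-\kappa_0$ is a homomorphism from all of $D$ to the $\F_2$-vector space $\fm_A/\fm_A\fj$. Extending our functional to this space extends $\xi|_{D_0}$ to $D$.

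By Lemma~\ref{selF}, $\xi$ is therefore unramified above $B$. A Frobenius element $\phi$ there lies outside $G_0$, so the localization of $\xi$ is determined by $\xi(\phi^2)$. But $b(\phi^2)=\tr\rho(\phi)\cdot b(\phi)=0$, and likewise $b_0(\phi^2)=0$ because $a_\fb(E)=0$. Thus $\xi$ is a coboundary. It vanishes at $\tau$, so it is zero. This proves \eqref{claim}.

By Nakayama's lemma, $\fj=2A$. Hence $a$ and $a_0$ are characters of $G_0$ modulo $4$. We set $\theta=a/a_0\bmod2\fm_A$. For $g\notin G_0$ we have
$$\rho(g^2)=\tr\rho(g)\cdot\rho(g)-\eps(g).$$
The off-diagonal entries show that $\tr\rho(g)\in2A$, and then $a(g^2)\equiv-\eps(g)\pmod{2\fm_A}$. The same holds for $a_0$, so $\theta(g^2)=1$. Thus $\theta$ is trivial on the image of the transfer from $G_F$, and by class field theory it is a character of $T(\A_F)/T(F)$. Assertion (ii) follows from $ad\equiv\eps\pmod 4$.

At $\fq\mid\fn$, \eqref{claim} gives $\kappa\equiv\kappa_0\pmod{2\fm_A}$ on $D_0$. By \eqref{tate}, $\theta|_{D_0}$ is the restriction of the unramified character of $D$ that sends Frobenius to $\eta_\fq(\Frob_\fq)a_\fq(E)$. The norm of $\sqrt\Delta$ has odd valuation, which gives (i) at $\fq$.

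Above $B$, hypothesis (b) gives $\theta+\theta^{-1}=2$ on inertia, so $\theta^2=1+2(\theta-1)=1$ there. The class of $\delta$ in the cyclic group $\F_{q^2}^\times/\F_q^\times$ has order $2$, and it is a square because $4\mid q+1$. So $\theta_v(\delta)=1$. At the remaining finite $v\notin\Sigma$, the character $\theta$ is unramified and $\delta$ is represented by a unit.
\end{proof}

\subsection{The Fricke involution over the quartic field}

Consider the level of $Z_J$, together with the levels obtained from it by passing to an Iwahori subgroup at one or both primes above $\fb$. Let $H$ be the sum, over these levels and over $1\le m\le n$, of the cohomology groups with coefficients $\cO/2^m$, localized at $\fm$. Let $\T$, $I$ and $\rho$ be given by Theorem~\ref{galois} and Remark~\ref{glue}. Above $\fb$ we include in $\T$ only the operators $z_v$, where $z_v$ means $T_v$ at hyperspecial level.

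\begin{lemma}\label{compat}
{\rm (i)} We have $U_\fq=-w_\fq$ on $H$ for every $\fq\mid\fn$.

{\rm (ii)} Let $\gamma$ be in inertia at the place above $r$, and let $\phi$ be a Frobenius element there. Then $\tr\rho(\gamma\phi)-\tr\rho(\phi)$ is nilpotent, with exponent bounded in terms of $n$ only.
\end{lemma}

\begin{proof}
Let $F'$ be the compositum of $F$ with two further imaginary quadratic fields, in each of which $2$, $r$ and all primes below the level split. Then $[F':\Q]=16$, the prime $r$ is special for $F'$, and the maximal real subfield of $F'$ has at least four places above $2$. We give $F'$ the same local levels as $F$. Applying Lemma~\ref{brauer} twice, we find that a relation among Hecke operators modulo $2$ over $F'$ holds over $F$ after applying $\Br$ and taking an absolutely bounded power.

(i) By \eqref{iw}, it is enough to show that the cohomology at $\fm$ vanishes when the level is made hyperspecial at $\fq$. For odd $\fq$ this follows from Theorem~\ref{galois}(i), because $E[2]$ is ramified at $\fq$.

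Suppose it fails at some $\fq\mid2$. Make the level hyperspecial at as many further places above $2$ as possible, keeping the cohomology nonzero. By \eqref{iw}, $U_v=-w_v$ is then invertible at the remaining places above $2$. The resulting system of eigenvalues also occurs over $F'$. By Theorem~\ref{galois}(iv) and \cite[Cor.~2.2.6]{Ki}, $E[2]$ is finite flat at $\fq$. Fontaine's bound \cite[Thm.~A]{Fo} then says that the upper ramification groups of index greater than $2\,\ord_\fq(2)-1$ act trivially on $E[2]$. But $\Delta$ has odd valuation, so $F_\fq(\sqrt\Delta)/F_\fq$ has its break at $2\,\ord_\fq(2)$. This is a contradiction.

(ii) The representation given by Theorem~\ref{galois} over $F'$ is unramified above $r$. By Chebotarev's theorem, $\Br$ carries its trace to that of $\rho|_{G_{F'}}$, up to operators that act on the mod $2$ cohomology nilpotently, with absolutely bounded exponent. The place above $r$ splits in $F'$. So an absolutely bounded power of a lift of our element to $\T$ kills the cohomology modulo $2$. The $n$-th power of that kills $H$.
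\end{proof}

\begin{proposition}\label{overF}
For suitable $n=n(K)$ and $s=s(n)$, there is a $j_1$, independent of $J$, such that the following hold when $J\geq j_1+n$ and $j_1\le j\le J$.
\begin{itemize}
\item[{\rm (i)}] If $j<J$, the pullback $H^i(Z_j,\bar\cV)_\fm\to H^i(Z_{j+1},\bar\cV)_\fm$ is zero for $i\ne2$.
\item[{\rm (ii)}] Both $w$ and $2^{j_1}\Gamma$ act trivially on $H^2(Z_j,\bar\cV)_\fm$.
\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1: the coefficients $\cV$.} Let $v$ lie above $\fb$. Cohomology with coefficients in $\cC(\Z/2^m)$ is computed, up to a shift, by the total complex of
$$C^\bullet({\rm hyperspecial})\stackrel{p^*}\longrightarrow C^\bullet({\rm Iwahori})\stackrel{p_*}\longrightarrow C^\bullet({\rm hyperspecial}),$$
where $C^\bullet$ denotes cochains modulo $2^m$. Since $q+1=0$ here, \eqref{iw} and \eqref{z} show that $z_v$ is an endomorphism of this complex, and that $(p_*w_v,w_vp^*)$ is a null-homotopy for it.

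Apply this at both primes above $\fb$, and put $\T_1=\T/(I,\ z_v:v\mid\fb)$. Filtering the total complex gives an absolute constant $N_1$ such that
\begin{equation}\label{nil}
\mbox{if a Hecke operator $t$ vanishes in $\T_1$, then $t^{N_1}$ kills $H^*(Z_J,\cV/2^m)_\fm\otimes\cO$ for all $m\le n$.}
\end{equation}

{\it Step 2: consequences of reciprocity.} Let $A$ be a local factor of $\T_1$. We check that Proposition~\ref{recip} applies to $\rho$ over $A$. The ramification hypothesis and (b) follow from Theorem~\ref{galois}(i) and (ii). It remains to check (a).

Let $\fq\mid2$. By Lemma~\ref{compat}(i), Theorem~\ref{galois}(iii) applies, with $\eta^2=1$. Choose $h\in G_{F_\fq}$ acting nontrivially on $E[2]$. Then $\rho(h)-\eta(h)$ has determinant zero and is nonzero modulo $\fm_A$. Its image is therefore a free direct summand of rank one, on which $G_{F_\fq}$ acts by $\eps\eta$. So (a) holds with $\eta_\fq(\Frob_\fq)=U_\fq$.

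Let $\fq\mid\fn$ be odd. The image of inertia is a cyclic $2$-group. Its generator has trace $2$ and determinant $1$, and is not scalar modulo $\fm_A$, so it is conjugate to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The tame relation makes Frobenius upper triangular, with diagonal entries $\N\fq\cdot y$ and $y$. The determinant gives $y^2=1$, so (a) holds. The trace gives $(\N\fq+1)(y-U_\fq)=0$, and hence $2^c(y-U_\fq)=0$.

Let $\theta$ be the resulting character. At the places above $\fa$ and $\fp$, compare Proposition~\ref{recip}(ii) with Theorem~\ref{galois}(ii). Since $x-x'$ is a unit, $\theta$ is given on inertia by the diamond operators or by their inverses.

At the place above $r$, $\theta(\gamma)-1$ is a unit multiple of $\tr\rho(\gamma\phi)-\tr\rho(\phi)$ modulo $2\fm_A$. By Lemma~\ref{compat}(ii), $\theta(\gamma)$ has $2$-power order bounded in terms of $n$. Choose $2^s$ larger than this bound. Since $-1$ is a $2^s$-th power in $\F_{r^2}^\times$, we get $\theta_r(\delta)=1$.

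The relation $\prod_v\theta_v(\delta)=1$ now reads
$$w':=\prod_{v\mid\fa}\langle-1\rangle_v\prod_{\fq\mid\fn}(-\eta_\fq(\Frob_\fq))\ \equiv\ w_E:=\prod_{\fq\mid\fn}(-a_\fq(E))\pmod{2\fm_A}.$$
Write $w'=w_E(1+2y)$ with $y\in\fm_A$. From $w'^2=1$ we get $4y(1+y)=0$, so $2(w'-w_E)=0$. Since also $2^c(w-w')=0$, we conclude that
\begin{equation}\label{sign}
2^{c+1}(w-w_E)=0\quad\mbox{in }\T_1.
\end{equation}

Next apply $\prod_v\theta_v=1$ to $u_1$ and $u_2$. The terms away from $\fp$ have bounded order. By \eqref{units}, a subgroup of $\Gamma$ of bounded index is trivial in $\T_1/2$. By \eqref{nil}, there is a bounded $j_1$ such that $2^{j_1}\Gamma$ acts trivially on $H^*(Z_J,\cV/2^m)_\fm$ for all $m\le n$.

{\it Step 3: proof of {\rm (i)}.} We pass to homology, which is dual to cohomology. Write
$$R=\F_2[\Gamma]=\F_2[t_1,t_2]/(t_1^l,t_2^l),\qquad l=2^J,\qquad I_j=(t_1^{2^j},t_2^{2^j}).$$
By Lemma~\ref{vanish}(ii), the chains of $Z_J$ with coefficients in $\bar\cV$, localized at $\fm$, are represented by a complex $P=(P_4\to P_3\to P_2)$ of finite free $R$-modules. The complex $P/I_jP$ computes $H_*(Z_j,\bar\cV)_\fm$.

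By Step 2, a bounded power of each $t_i$ kills $H_*(P)$. So there are a bounded $a$ and homotopies $h_i$ with $t_i^a=\partial h_i+h_i\partial$. Increase $j_1$ so that $2^{j_1}\ge a$. Let $\xi\in P_4$ or $\xi\in P_3$ satisfy $\partial\xi\in I_{j+1}P$. We show that $\xi$ is a boundary modulo $I_j$.

If $\xi\in P_4$, then $t_1^a\xi=h_1\partial\xi\in I_{j+1}P$, so $\xi\in I_jP$.

If $\xi\in P_3$, we use $t_i^a=\partial h_i$ on $P_2$ to change $\xi$ by an element of $I_jP$ so that $\partial\xi=0$. Then $t_i^a\xi=\partial h_i\xi$. The element $t_2^ah_1\xi-t_1^ah_2\xi$ is a cycle in $P_4$. It is therefore killed by $t_1^a$, and so lies in $t_1^{l-a}P\subset t_1^aP$. It follows that $h_1\xi=t_1^a\zeta+t_2^{l-a}\zeta'$ for some $\zeta,\zeta'\in P_4$. Then $t_1^a(\xi-\partial\zeta)\in t_2^{l-a}P$, and hence
$$\xi-\partial\zeta\in(t_1^{l-a},t_2^{l-a})P\subset I_jP.$$

{\it Step 4: proof of {\rm (ii)}.} Let $W=H_2(Z_J,\cV)_\fm$. Degree $2$ is the lowest that occurs, and $2^{j_1}\Gamma$ acts trivially on $W$. So for all $j\ge j_1$ we have
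$$H_2(Z_j,\cV)_\fm=W,\qquad H_2(Z_j,\bar\cV)_\fm=W/2W.$$
Consider the exact sequences
$$H_3(Z_j,\cV/2^{n-1})_\fm\longrightarrow W/2W\stackrel{2^{n-1}}\longrightarrow W.$$
By (i) and d\'evissage, a composite of $n-1$ transition maps is zero on the left-hand term. Hence the second arrow is injective, which means that $W$ is free over $\Z/2^n$.

We have $(w-w_E)^2=-2w_E(w-w_E)$. So \eqref{nil} and \eqref{sign} show that $2^{N_1(c+2)-1}(w-w_E)$ kills $W$. We take
$$n=N_1(c+2).$$
Then $w\equiv w_E\equiv1\pmod 2$ on $W$, which gives (ii).
\end{proof}

\subsection{Descent to $K$}

Write $\bar\cC=\cC(\F_2)$, and let $J$ be large.

\begin{proposition}\label{overK}
If $j_1\le j\le J-3$, then $w$ acts trivially on $H^1(X_{j+1},\bar\cC)_\fm$, and the pullback $H^2(X_j,\bar\cC)_\fm\to H^2(X_{j+1},\bar\cC)_\fm$ is zero.
\end{proposition}

\begin{proof}
Let $\sigma$ generate $\Gal(F/K)$, and let $g$ generate the diagonal subgroup of $2^{j_1}\Gamma$. Both $w$ and $g$ commute with $\sigma$. Choose a Hecke operator $t\equiv1\pmod\fm$ that acts on each $H^*(Z_j,\bar\cV)$ as the projector to the $\fm$-part. Then $t\cdot\sigma(t)$ acts as the same projector. Let $\hat H_j$ be the summand of $\hat H_\sigma(Z_j,\bar\cV)$ on which $t\cdot\sigma(t)$ is invertible.

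The spectral sequence of \S\ref{smith} filters $\hat H_j$ by subquotients of $H^b(Z_j,\bar\cV)_\fm$ for $b=2,3,4$, and the piece with $b=2$ is a subspace. By Proposition~\ref{overF}(i), the image of $\hat H_j$ in $\hat H_{j+2}$ lies in that subspace. By Proposition~\ref{overF}(ii), $w$ and $g$ act trivially on this image.

By Lemma~\ref{brauer}, $\hat H_j$ surjects onto $\hat H_\sigma(X_j,\bar\cC\otimes\bar\cC)_\fm$. The Tate cohomology of $\bar\cC\otimes\bar\cC$ under the interchange of factors is $\bar\cC$, by way of $x\mapsto x\otimes x$. Since $H^b(X_j,\bar\cC)_\fm$ vanishes for $b\neq1,2$, the hypercohomology spectral sequence degenerates. We obtain a natural surjection
$$\hat H_j\to H^1(X_j,\bar\cC)_\fm[u^{\pm1}].$$
Pullback is injective on $H^1$ by Lemma~\ref{vanish}(i). So $w$ and $g$ act trivially on $H^1(X_j,\bar\cC)_\fm$ for $j_1\le j\le J-2$.

For $j\le J-3$, it follows that the pullback $H^1(X_j,\bar\cC)_\fm\to H^1(X_{j+1},\bar\cC)_\fm$ is an isomorphism, since its image consists of the invariants of the covering involution. The composite of pullback and transfer is $2=0$, so the transfer on $H^1$ is zero. By Poincar\'e duality, so is the pullback on $H^2$.
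\end{proof}

\subsection{Nonvanishing of the central value}

A point $(z,g)$ of $X$ is fixed by $w$ exactly when some $\gamma\in G(K)$ satisfies $\gamma z=z$ and $\gamma g\cU=g\delta\cU$. This $\gamma$ is unique and has order $2$. We call $-\det\gamma\in K^\times/K^{\times2}$ the {\it type} of the point. The type is locally constant on $X^w$. It has odd valuation at the primes dividing $\fn$, and so is not a square.

Let $Y$ be the set of fixed points of type $\Delta$. Let $z_0\in\mathcal H$ be the point fixed by $\delta$ on the geodesic from $0$ to $\infty$, and let $y_0=(z_0,1)\in Y$.

\begin{lemma}\label{fixed}
The orbit map of $y_0$ identifies $Y$ with a quotient group of $T(\A_K)/T(K)$, which is a finite union of circles. The Hecke correspondences act on fixed loci as follows.
\begin{itemize}
\item If $v$ splits in $M$, then $T_v$ acts on $Y$ as the sum of the translations by $g_v$ and $g_v^{-1}$, where $g_v$ is a uniformizer at a prime of $M$ above $v$.
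\item The operator $U_\fa$ acts on $Y$ as translation by an element $g_\fa$.
\item If $v$ is inert in $K(\sqrt\nu)$, then $T_v$ acts as zero on the points of type $\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
An involution of type $\Delta$ is conjugate to $\delta$. So $Y$ is the quotient of
$$\{(z,g\cU):\ \delta z=z,\ g^{-1}\delta g\in\delta\cU\}$$
by the centralizer of $\delta$, which contains $T(K)$ with index $2$. This set is a product of local sets. At infinity it is the axis of $\delta$. At $v\nmid\fn\fa$ it is the set of vertices fixed by $\delta$. At $v\mid\fn$ it consists of the two orientations of one edge. Each of these is a single orbit of $T(K_v)$. At $\fa$ there are two orbits, one for each direction along the apartment of $T$, and the other coset of the centralizer interchanges them. This proves the first assertion.

The fixed points of the correspondence $T_v$ above a given point are the neighboring vertices fixed by $\gamma$. There are two if $v$ splits in the field generated by $\gamma$, and none if it is inert. For $U_\fa$, exactly one continuation of the oriented edge is fixed.
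\end{proof}

The polynomial $x^2-a_\fa(E)x+\N\fa$ has a root $\lambda\in\cO$ that reduces to $\omega$. Since $E$ is modular, there is a primitive class $\alpha\in H^1(X,\cO)_\fm$ with
$$T_v\alpha=a_v(E)\alpha,\qquad U_\fa\alpha=\lambda\alpha,\qquad w\alpha=\pm\alpha.$$
If $B=\emptyset$, put $\beta=\alpha$. Otherwise put $\beta=w_\fb p^*\alpha$, a class on $X$ with coefficients in the functions on $\PP^1(\F_q)$. Since $p_*\beta=a_\fb(E)\alpha=0$, in both cases we have $\beta\in H^1(X,\cS(\cO))_\fm$. By Ihara's lemma, its reduction $\bar\beta$ has nonzero image in $H^1(X,\cC(k))_\fm$.

The class $\bar\beta$ is $w$-invariant and lies in the lowest nonzero degree. So it lifts uniquely to a class $\tilde\beta\in H^1_w(X,\cS(k))_\fm$ with the same Hecke eigenvalues. By Lemma~\ref{vanish}(i), we may regard all these classes as compactly supported.

\begin{lemma}\label{point}
In localized equivariant cohomology, $\tilde\beta$ restricts to zero on $X^w\setminus Y$, and to a nonzero class at $y_0$.
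\end{lemma}

\begin{proof}
For any type $\nu\ne\Delta$ there is a prime $v$, inert in $K(\sqrt\nu)$, with $a_v(E)$ odd. The first assertion therefore follows from Lemma~\ref{fixed}.

Since $\fb$ is inert in $M$, the element $\delta$ acts freely on $\PP^1(\F_q)$. The sequence $0\to\cS(k)\to k[\PP^1]\to k\to0$ therefore identifies $\hat H_w(Y,\cS(k))$ with $H^*(Y,k)[u^{\pm1}]$. (If $B=\emptyset$, this is immediate.) Let $f\in H^0(Y,k)$ and $f'\in H^1(Y,k)$ be the components of $\tilde\beta|_Y$.

Suppose that $f=0$. The fundamental group of each circle in $Y$ is commensurable with $\langle u_1\rangle$. So once $j$ exceeds a bounded quantity, every component of $X_j^w$ lying over $Y$ covers its image with even degree. Fix such a $j\ge j_1$, and take $J\ge j+n+3$. Then $f'$ pulls back to zero, and the pullback of $\tilde\beta$ to $X_j$ is killed by some power $u^m$.

Now use coefficients $\cC(k)$. In the spectral sequence for $X_j$, the class $u^m\bar\beta\in H^m(\langle w\rangle,H^1_\fm)$ is the differential of a class with values in $H^2_\fm$. By Proposition~\ref{overK}, it follows that
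$$u^m\bar\beta=0\quad\mbox{in }\ H^m\big(\langle w\rangle,H^1(X_{j+1},\cC(k))_\fm\big),$$
and that $w$ acts trivially on the coefficient group here. So $\bar\beta$ pulls back to zero in $H^1(X_{j+1},\cC(k))_\fm$. This contradicts Lemma~\ref{vanish}(i).

Thus $f$ is a nonzero function on the finite group $\pi_0(Y)$. Every $g\in\pi_0(Y)$ is the class of some $g_v$. So by Lemma~\ref{fixed}, $f(g)+f(g^{-1})$ is a multiple of $f(y_0)$, and $f(gg_\fa)=\omega f(g)$. If $f(y_0)=0$, then $f(g)=f(g^{-1})$ for all $g$, and hence
$$\omega f(g)=f(gg_\fa)=f(g^{-1}g_\fa^{-1})=\omega^{-1}f(g).$$
This forces $f=0$. Therefore $f(y_0)\neq0$.
\end{proof}

We can now evaluate the period. Let $V\subset\A_K^\times$ be the group of id\`eles that have absolute value $1$ at every place and are congruent to $1$ modulo $\fa$. Then $C=K^\times\backslash\A_K^\times/V$ is a finite union of oriented lines. The orbit map $y\mapsto{\rm diag}(y,1)\cdot y_0$ is a proper map $C\to X$. Since $\delta$ inverts the diagonal torus, this map carries $y\mapsto y^{-1}$ to $w$.

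Suppose $y$ is a fixed point of $C$, so that $y^2\in\mu V$ with $\mu\in K^\times$. Its image has type $\mu\Delta$. If this image lies in $Y$, then $\mu$ is a square, and we may assume that $y^2\in V$. Then $y\in\pm V$. Hence {\it the identity is the only fixed point of $C$ that maps to $Y$}.

Next we define a functional $\ell_y$ on the fiber of $\cS$ over $y\in C$. If $B=\emptyset$, it is the identity. Otherwise put
\begin{equation}\label{ell}
\ell_y(\varphi)=\varphi(0)+\!\!\sum_{\substack{x\in\F_q^\times\\ \chi_\fb(x)=\chi(y)}}\!\!\varphi(x)
\ =\ \frac{\varphi(0)-\varphi(\infty)}2+\frac{\chi(y)}2\sum_{x\in\F_q^\times}\chi_\fb(x)\varphi(x),
\end{equation}
where the second expression is valid after inverting $2$. This is compatible with the action of $V$, so it defines a map of local systems on $C$. The element $\delta$ acts on $\PP^1(\F_q)$ by $x\mapsto1/(\Delta x)$. It interchanges $0$ with $\infty$, and squares with nonsquares. Hence $\ell_{y^{-1}}(\delta\varphi)=-\ell_y(\varphi)$, and $\ell$ is equivariant modulo $2$.

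At the identity, $\ell_1$ is the sum over a set of representatives for $\PP^1(\F_q)/\langle\delta\rangle$. It therefore induces an isomorphism from the Tate cohomology of $\cS(k)$ to $k$.

Now integrate the compactly supported equivariant class $\ell(\tilde\beta)$ over $C$. Lines interchanged by $w$ contribute equal amounts, which cancel. On a stable line, the integral is the coefficient of $u$ in the restriction to the fixed point. By Lemma~\ref{point}, only the line through the identity contributes, and its contribution is nonzero. Thus
$$\int_C\ell(\beta)\in\cO^\times.$$

Finally, extend scalars to $\mathbb C$ and represent $\alpha$ by a rapidly decreasing differential form coming from $\pi$. The values of $\beta$ at $0$ and $\infty$ are translates of $\alpha$ by diagonal matrices, so the first term on the right of \eqref{ell} integrates to zero. In both cases, then, our integral is a finite linear combination of Hecke integrals
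$$\int_{K^\times\backslash\A_K^\times}\varphi({\rm diag}(y,1))\,\chi(y)\,d^\times y,\qquad\varphi\in\pi.$$
Each of these is a multiple of the central value of $L(\pi\otimes\chi,s)$ \cite[\S11]{JL}. Therefore $L(E^\chi,1)\ne0$. This proves Theorem~\ref{crit0}.

For Theorem~\ref{crit1}, it remains to check that $S_2(E^\chi)=0$. By Lemma~\ref{local}, $E$ and $E^\chi$ have the same local conditions away from $\fb$. By hypothesis (c) and Poitou--Tate duality, the classes satisfying these conditions form a group of order $2$, namely $S_2(E)$. Its nonzero element is unramified and nonzero at $\fb$, so it does not lie in $\cL_\fb(E^\chi)$. $\Box$

\section{Proof of Theorem \ref{main}}

Let $n=n(K)$. Since $K$ is neither $\Q(\sqrt{-1})$ nor $\Q(\sqrt{-2})$, it is not contained in $\Q(\mu_{2^\infty})$. So infinitely many primes of $K$ of degree one have norm congruent to $-1$ modulo $2^n$. Choose three of them, $\fb_1,\fb_2,\fb_3$, in a single ray class modulo $4$. Choose a prime $\fa$ of degree one in the inverse class, and a prime $\ell_0\equiv1\pmod4$ that splits in $K$. We may assume that the five residue characteristics are distinct, at least $5$, and unramified in $K$.

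Then $\fa\fb_i=(d_i)$ with $d_i\equiv1\pmod 4$, and the character $\chi_i$ of $K(\sqrt{d_i})/K$ is ramified exactly at $\fa$ and $\fb_i$.

Let $\mathcal F$ be the family of elliptic curves $E$ over $K$ such that:
\begin{itemize}
\item the minimal discriminant of $E$ is squarefree, and is divisible by every prime above $2$ and by exactly one prime above $\ell_0$;
\item $E$ has good reduction at $\fa$, at the $\fb_i$, and at their conjugates;
\item the reduction of $E$ at $\fa$ has no rational point of order $2$;
\item the reduction of $E$ at each $\fb_i$ is isomorphic to $y^2=x^3+x$.
\end{itemize}
This is a large family. By Theorem~\ref{modular}, $100\%$ of its members are admissible. Since $\N\fb_i\equiv3\pmod4$, the last condition gives $a_{\fb_i}(E)=0$, makes $\Delta$ a nonsquare at $\fb_i$, and gives $\#E(K_{\fb_i})/2E(K_{\fb_i})=2$.

By Theorem~\ref{avg}, the curves with $\#S_2(E)\ge4$ have upper density at most $2/3$ in $\mathcal F$. Those having a nonzero Selmer element that is locally trivial at all three $\fb_i$ have upper density at most $1/4$. So a lower density of at least
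$$1-\frac23-\frac14=\frac1{12}$$
of the curves in $\mathcal F$ satisfy the hypotheses either of Theorem~\ref{crit0}, or of Theorem~\ref{crit1} for some $\fb_i$.

For each such curve, one of $E$, $E^{\chi_1}$, $E^{\chi_2}$, $E^{\chi_3}$ has trivial $2$-Selmer group and nonzero central value. Twisting by $\chi_i$ is injective, and it multiplies heights by a bounded factor. The number of curves of height less than $X$ grows like a fixed power of $X$, so \eqref{precise} follows. $\Box$

\section{Conclusion and future work}

The proportion that we obtain is small, because the family $\mathcal F$ is cut out by restrictive local conditions. It can be at most the proportion of curves of rank zero, which is expected to be one half. A majority would require rational points on curves of root number $-1$, and no construction of these is known over $K$.

The fields $\Q(\sqrt{-1})$ and $\Q(\sqrt{-2})$ are excluded from Theorem~\ref{main} only because they have no primes of norm $-1$ modulo $8$. That congruence, modulo $2^n$, is what allows $\cC(\F_2)$ to be lifted to $\Z/2^n$ at Iwahori level. Theorem~\ref{crit0} does hold for these two fields.

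For a CM field of larger degree, the main missing ingredient is Lemma~\ref{vanish}(ii), which we deduced from the congruence subgroup property. In general it is the vanishing conjecture of Calegari and Geraghty \cite{CG}.

\end{document}
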